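\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\bf C}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\begin{center}
{\Large \bf Algebraically Integrable Schr\"odinger Operators\\ and Locus Configurations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{1cm}

\noindent {\bf Abstract.} The structure of algebraically integrable Schr\"odinger operators $-\Delta+u(x)$ is determined in any dimension. The potential is only assumed to be holomorphic in a small ball, and the integrals to have constant highest symbols without common nontrivial zeros. It is proved that such an operator is an orthogonal sum of one-dimensional finite-gap operators and of rational, trigonometric or elliptic operators of Calogero--Moser type satisfying the locus conditions. Thus all other finite-gap potentials occur only through separation of variables. We also prove the conjecture of Chalykh, Feigin and Veselov that every affine locus configuration comes from the Baker--Akhiezer function of an equipped configuration.

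\section*{Introduction}

A one-dimensional Schr\"odinger operator is called finite-gap if it commutes with a differential operator of odd order. The classical example is the Lam\'e operator
$$
L=-\frac{d^2}{dx^2}+m(m+1)\wp(x),\qquad m\in{\bf N},
$$
together with its degenerations, in which $\wp(x)$ becomes $\sin^{-2}x$ or $x^{-2}$. On the line these examples are very special. A general finite-gap potential is expressed through the theta function of a hyperelliptic curve of arbitrary genus \cite{DMN}.

Commutative rings of partial differential operators were considered by Krichever \cite{K}. As a multidimensional version of the finite-gap property, Chalykh and Veselov \cite{ChV} proposed that $L=-\Delta+u(x)$ should belong to a supercomplete commutative ring. Such an operator is called algebraically integrable. The basic examples are the Calogero--Moser operators with integer parameters and their deformations \cite{ChV,VSCh,BEG,CEO}, and the planar operators of Berest and Lutsenko \cite{BL}. Their potentials have the form
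\begin{equation}\label{cm}
u(x)=u_0+\sum_{j=1}^K m_j(m_j+1)(\alpha_j,\alpha_j)\,\wp\big((\alpha_j,x)+c_j\big),\qquad m_j\in{\bf N},
\end{equation}
where $\wp$ is a Weierstrass function or one of its degenerations.

Chalykh, Feigin and Veselov \cite{CFV} explained the rational examples through the Baker--Akhiezer (BA) function. They showed that a linear configuration of hyperplanes has a BA function exactly when it satisfies the locus equations. For the potential (\ref{cm}) these equations are
\begin{equation}\label{locus}
\sum_{j\ne i}m_j(m_j+1)(\alpha_j,\alpha_j)(\alpha_i,\alpha_j)^{2s-1}\wp^{(2s-1)}\big((\alpha_j,x)+c_j\big)=0,\qquad 1\le s\le m_i,
\end{equation}
on every hyperplane along which only the $i$-th term is singular. They express the triviality of the local monodromy.

In this theory the form (\ref{cm}) is put in from the start. Less has been known about arbitrary potentials. Ochiai, Oshima and Sekiguchi \cite{OOS} classified the integrable operators whose integrals are invariant under a classical Weyl group. Berest and Veselov \cite{BV1,BV2} showed, for meromorphic potentials, that the singularities must lie on hyperplanes. We refer to \cite{Ch2} for a survey and to \cite{KOZ} for the spectral geometry of general commutative rings. These results do not decide whether there are genuinely multidimensional finite-gap Schr\"odinger operators beyond (\ref{cm}).

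We prove that there are none. Every algebraically integrable Schr\"odinger operator splits into one-dimensional finite-gap operators and operators with potential (\ref{cm}) and trivial local monodromy. No symmetry, periodicity, decay or meromorphic continuation of the potential is assumed. Integrability is understood in the strong sense of \cite{CEO}: the highest symbols have no common zero except the origin. The precise statement is in Section 1.

The main step is made in Section 2. It concerns commutative rings of ordinary differential operators with a small parameter, and identifies the first term which depends on $x$. In Section 3 we apply it along the hypersurfaces in the space of the spectral variables, and find that $u$ is a finite sum of algebro-geometric plane waves. In Section 4 we derive the locus conditions. In Section 5 we transfer them to a commutative algebraic group and show that two plane waves in non-orthogonal directions must be built from the same Weierstrass function.

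In Section 6 we return to the rational case and prove the conjecture from \cite[Section 5.2]{CFV} on the BA functions of affine configurations. As a result, the construction of that paper gives all algebraically integrable Schr\"odinger operators with rational potentials.

\section*{1. Supercomplete rings and the main theorem.}

Let $\Omega\subset\C^n$, $n\ge2$, be a ball centred at the origin. We write the full symbol of a differential operator of order $N$ with holomorphic coefficients in $\Omega$ as
$$
Q=q+Q_1(x,k)+Q_2(x,k)+\ldots,
$$
where $q=Q_0$ is the highest symbol and $Q_j$ is homogeneous of degree $N-j$ in $k$. The scalar product $(\,,)$ is complex bilinear.

{\bf Definition.} {\it A commutative $\C$-algebra $R$ of such operators is supercomplete if the highest symbols of its elements do not depend on $x$, and the graded algebra $S\subset\C[k]$ spanned by them has the following properties:

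(S1) $\C[k]$ is a finitely generated $S$-module;

(S2) the field of fractions of $S$ is $\C(k)$.

\noindent The operator $L=-\Delta+u(x)$ is algebraically integrable if it belongs to a supercomplete ring.}

Usually one starts with commuting operators $L_1=L,\ldots,L_n$ whose constant highest symbols vanish simultaneously only at $k=0$. One then asks for a further commuting operator whose highest symbol separates the points of their generic common level set \cite{VSCh,CEO}. These operators generate a supercomplete ring. Indeed, a symbol which Poisson commutes with $n$ independent functions of $k$ does not depend on $x$. Condition (S2) says that the ring has rank one.

By (S1) the algebras $S$ and $R$ are finitely generated. By (S1) and (S2) there is a homogeneous polynomial $\varkappa\ne0$ such that
\begin{equation}\label{cond}
\varkappa\,\C[k]\subset S .
\end{equation}

Let $u$ have a pole along a non-isotropic hyperplane, given by $x_1=0$ in orthonormal coordinates $x=(x_1,x')$. Following \cite[Theorem 2.1]{CFV}, we say that $L$ has {\it trivial local monodromy} there if
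\begin{equation}\label{laur}
u=\frac{m(m+1)}{x_1^2}+\sum_{s\ge0}c_s(x')x_1^s
\end{equation}
with $m\in{\bf N}$ and $c_1=c_3=\ldots=c_{2m-1}=0$. For a discrete subgroup $\Lambda\subset\C$ of rank $0$, $1$ or $2$ put
$$
\wp_\Lambda(t)=t^{-2}+\sum_{0\ne\omega\in\Lambda}\big((t-\omega)^{-2}-\omega^{-2}\big).
$$

{\bf Theorem 1.1.} {\it Let $L=-\Delta+u(x)$ be algebraically integrable in $\Omega$. Then:

1) $u$ extends to a meromorphic function on $\C^n$ of the form
\begin{equation}\label{waves}
u(x)=u_0+\sum_{\alpha\in{\cal A}}u_\alpha((\alpha,x)),
\end{equation}
where ${\cal A}$ is a finite set of noncollinear vectors with $(\alpha,\alpha)=1$, and the $u_\alpha$ are nonconstant one-dimensional finite-gap potentials;

2) $L$ has trivial local monodromy around every polar hyperplane;

3) $\C^n$ is an orthogonal direct sum of subspaces, and $L$ is a sum of Schr\"odinger operators on them. Each summand is either a one-dimensional finite-gap operator, or has a potential (\ref{cm}) with one and the same function $\wp=\wp_\Lambda$ in all its terms.}

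The proof occupies Sections 2--5.

\noindent {\it Remark.} Condition (S1) cannot be dropped. For an arbitrary function $f$ the operator $-\Delta+f(x_1+ix_2)$ in $\C^2$ commutes with $\partial_1+i\partial_2$, and the two highest symbols generate $\C(k)$.

We shall need two preliminary facts.

{\bf Lemma 1.2.} {\it Let $u$ be holomorphic in a domain $U$. Let $Q$ commute with $L$ and have formal power series coefficients at a point of $U$. Then these series converge and can be continued along every path in $U$.}

{\bf Proof.} The equation $[L,Q]=0$ expresses $(k,\nabla_x)Q_j$ through $u$, the $Q_i$ with $i<j$, and their derivatives. Put $d=N-j$. By the representation theory of $sl_2$, the operator $(k,\nabla_x)$ is injective on polynomials of bidegree $(d+1,d)$ in $(x,k)$. Hence all derivatives of order $d+1$ of the coefficients of $Q_j$ are constant linear combinations of derivatives of the coefficients of $(k,\nabla_x)Q_j$. The claim follows by induction on $j$ and integration.

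\medskip
Consider the series $v\in\C[[t]]$ for which some operator $\partial^a+av\,\partial^{a-2}+\ldots$, $a\ge2$, with coefficients in $\C[[t]]$ commutes with monic operators of all sufficiently large orders. We denote by ${\cal K}$ the set of {\it finite sums} of such series. It contains $0$ and is preserved by the scaling $v(t)\mapsto\lambda^2v(\lambda t)$.

We use the classical description of the rings of ordinary differential operators of rank one \cite{K,Mu,SW} in the following form. Each of the above series equals $(\log\tau)''$, where $\tau$ is an entire function of the form
\begin{equation}\label{tau}
\tau(t)=e^{bt^2}\,\theta(Ut+\zeta)\,W[f_1,\ldots,f_d].
\end{equation}
Here $\theta$ is the theta function of the Jacobian $J$ of the normalised spectral curve ($\theta=1$ in genus zero), and $W$ is the Wronskian. Each $f_i$ is a finite linear combination of functions
$$
t^je^{ct}\,(\partial^\beta\theta)(Ut+\zeta')/\theta(Ut+\zeta).
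$$
For a smooth curve $d=0$. In general the spectral module is cut out from the module of a line bundle on the normalisation by $d$ linear conditions at the points over the singularities. The $f_i$ are the values of these functionals on the BA function of that bundle, and (\ref{tau}) is the formula for the resulting Darboux transformation. Up to the exponential of a linear function, $\tau$ is the tau-function of \cite{SW}, which is entire.

For a connected commutative algebraic group $G$ we denote by $\bar G$ a smooth projective equivariant compactification \cite{Se}.

{\bf Lemma 1.3.} {\it Let $v\in{\cal K}$.

1) We have $v=(\log\tau)''$ with $\tau$ entire of order at most two. In particular, $v'$ is determined by the zeros of $\tau$, and has a pole unless $v'=0$.

2) There are a connected commutative algebraic group $G$, a one-parameter subgroup $\iota:\C\to G$ with Zariski dense image, and a rational function $f$ on $G$ such that $v=f\circ\iota$ and $f$ has no pole along any component of $\bar G\setminus G$.}

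{\bf Proof.} The first statement follows from (\ref{tau}) and Hadamard's factorisation theorem.

The function $e^{s}(\partial_w+y)^\beta\theta(w+\zeta')/\theta(w+\zeta)$ of $(w,s,y)$ is rational on an extension of $J$ by a commutative linear group. So each $f_i$ is the restriction of a rational function on such an extension to a one-parameter subgroup. Take the product of these groups over all summands of $v$, and let $G$ be the Zariski closure of the one-parameter subgroup. Let $D$ be its generator. We obtain $f=f_0+D^2\log f_*$, where $f_*$ is rational and $f_0$ is pulled back from an abelian variety by a surjective homomorphism.

A boundary divisor is stable under $G$. Hence $D$ is tangent to it, and $D\log f_*$ has no pole along it. The homomorphism extends to $\bar G$ and maps the divisor onto the abelian variety, so $f_0$ has no pole along it either.

\section*{2. Commuting ordinary differential operators with a small parameter.}

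Fix an integer $\mu\ge1$ and put $\hbar=z^\mu$. Let ${\cal W}$ be the space $\C[[x,p,z]]$ with the product
$$
f*g=\sum_{j\ge0}\frac{\hbar^j}{j!}\,\partial_p^jf\,\partial_x^jg ,
$$
so that $p$ stands for $\hbar\partial_x$. Put $\{f,g\}=\hbar^{-1}[f,g]$. Then $\{p,g\}=g_x$, and $\{f,g\}\equiv f_pg_x-f_xg_p$ modulo $z$.

{\bf Definition.} {\it An element $P\in{\cal W}$ is admissible if $P\equiv F(p)$ modulo $z$ with $F'\ne0$, and for every sufficiently large $j$ it commutes with an element which is congruent modulo $z$ to a series from $\C[[p]]$ of order exactly $j$.}

{\bf Theorem 2.1.} {\it Let $P$ be admissible and
\begin{equation}\label{px}
P_x\equiv z^\delta\,\Gamma(x,p)\pmod{z^{\delta+1}},\qquad 1\le\delta\le2\mu .
\end{equation}
If $\delta<2\mu$, then $\Gamma/F'$ has no pole at $p=0$. If $\delta=2\mu$, then the principal part of $\Gamma/F'$ at $p=0$ is $v'(x)/p$ for some $v\in{\cal K}$.}

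We first show that this principal part can be computed in other generators of ${\cal W}$.

{\bf Lemma 2.2.} {\it Assume (\ref{px}). Let $T\equiv\eta(p)$ modulo $z$, and $\{T,P\}\equiv z^\delta\,\widetilde\Gamma(x,p)$ modulo $z^{\delta+1}$. Then $\widetilde\Gamma-\eta'\,\Gamma$ is divisible by $F'$.}

{\bf Proof.} This is clear if $T_x=0$. Otherwise write $T=T|_{x=0}+z^lT^1$ with $l\ge1$ maximal, so that $T^1_x\not\equiv0$ modulo $z$. Then
$$
\{T,P\}=z^\delta\big(\eta'\,\Gamma+O(z)\big)-z^l\big(F'T^1_x+O(z)\big).
$$
Hence $l\ge\delta$, and the claim follows.

\medskip
{\bf Proof of Theorem 2.1.} We use induction on the order $a$ of $F-F(0)$, for all $\mu$ simultaneously. Replacing $z$ by one of its roots does not affect the statement.

{\it Step 1. Normal form.} Write $F-F(0)=\eta(p)^a$. The elements $T=\eta(p)$ and $X=x/\eta'(p)$ satisfy $[T,X]=\hbar$, and can be used as generators of ${\cal W}$ in place of $p,x$. In these generators $P\equiv F(0)+T^a$ modulo $z$.

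The terms divisible by $T^{a-1}$ in the higher orders are removed in the usual way. Suppose that the coefficient of $z^l$, $l\ge1$, contains $gT^{a-1}$, and choose $f$ with $af_X=g$. The automorphism $\exp(z^l\{f,\cdot\})$ changes $P$ by $-z^lgT^{a-1}$ modulo $z^{l+1}$. The composition of these automorphisms converges. So, after changing $X$ and $T$ by multiples of $z$ and subtracting from $P$ a series in $z$, we have
\begin{equation}\label{nf}
P=T^a+\sum_{i=0}^{a-2}c_i(X,z)T^i,\qquad c_i(X,0)=0,\quad c_0(0,z)=0 .
\end{equation}
If $a=1$, then $\{T,P\}=0$ and Lemma 2.2 proves the theorem with $v=0$. For $a\ge2$ we shall show that
\begin{equation}\label{goal}
\{T,P\}\equiv a\hbar^2v'(X)T^{a-2}\pmod{z\hbar^2},\qquad v\in{\cal K}.
\end{equation}
This is enough. By Lemma 2.2, the principal part of $\Gamma/F'$ is then zero for $\delta<2\mu$. For $\delta=2\mu$ it is that of $v'(x/\eta')/(\eta\,\eta'^2)$, which is $\lambda^3v'(\lambda x)/p$ with $\lambda=1/\eta'(0)$.

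From now on we write $x,p$ for $X,T$. The element (\ref{nf}) is still admissible, and it is an ordinary differential operator.

{\it Step 2. The Gelfand--Dickey flows.} Let $B_j$ be the differential part of $P^{j/a}$ \cite{GD}. It is a monic polynomial in $p$ of degree $j$, whose coefficients are universal polynomials in the $(\hbar\partial_x)^rc_i$. We have $B_j\equiv p^j$ modulo $z$, and $[B_j,P]$ has degree at most $a-2$ in $p$. We claim that the commutators $[B_j,P]$ span a finite-dimensional space over $\C((z))$.

Let ${\cal N}$ consist of all $Q\in{\cal W}$ for which $[Q,P]$ is a polynomial in $p$ of degree at most $a-2$. Since $\{Q,P\}\equiv-ap^{a-1}Q_x$ modulo $z$, the reduction of any $Q\in{\cal N}$ lies in $\C[[p]]$. Power series in $P$ converge in ${\cal W}$, so the reduction of the centraliser of $P$ is a $\C[[p^a]]$-module. By admissibility it contains $p^{j_0}\C[[p]]$ for some $j_0$. Thus every $Q\in{\cal N}$ can be written as
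$$
Q=Q'+\sum_{j<j_0}b_jB_j+zQ'',\qquad [Q',P]=0,\quad b_j\in\C,\quad Q''\in{\cal N}.
$$
Iterating, we get $[Q,P]\in\sum_{j<j_0}\C[[z]]\,[B_j,P]$. All $B_j$ lie in ${\cal N}$, and the claim follows.

{\it Step 3. Rescaling.} Let $\rho>0$ be the least of the numbers $\mu$ and ${\rm ord}_z c_i/(a-i)$. We may assume that $\rho$ is an integer. Put
$$
s=z^{-\rho}p=z^{\mu-\rho}\partial_x,\qquad
\widetilde P=z^{-a\rho}P=s^a+\sum_{i\le a-2}\tilde c_is^i,\qquad \widetilde B_j=z^{-j\rho}B_j .
$$
The coefficients $\tilde c_i=z^{-(a-i)\rho}c_i$ lie in $\C[[x,z]]$. So do the coefficients of $\widetilde B_j$ as a polynomial in $s$, since $\widetilde B_j$ is the differential part of $\widetilde P^{j/a}$.

By Step 2, finitely many Taylor coefficients in $(x,s)$ embed the $\C[[z]]$-module generated by the $[\widetilde B_j,\widetilde P]$ into a free module of finite rank. This module is therefore generated by the first few of these commutators. Consequently, for every large $j$ the operator $\widetilde P$ commutes with a monic polynomial $\widetilde Q_j\in\C[[x,z]][s]$ of degree $j$.

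Suppose that $\rho=\mu$. Then $s=\partial_x$, and setting $z=0$ we see that $v=\tilde c_{a-2}(x,0)/a$ belongs to ${\cal K}$. Since $c_i=\hbar^{a-i}\tilde c_i$, this gives (\ref{goal}).

{\it Step 4. The case $\rho<\mu$.} Let $\Phi(x,s)$ and $\Phi_j(x,s)$ be the reductions of $\widetilde P$ and $\widetilde Q_j$ modulo $z$. Now $\Phi$ Poisson commutes with every $\Phi_j$, and $\Phi\ne s^a$. We show that $\Phi_x=0$. The argument is a simple case of Seidenberg's theorem on derivations and integral closure \cite{Sei}.

Let ${\bf K}$ be an algebraic closure of $\C((x))$. The derivation ${\frak d}=\partial_x-(\Phi_x/\Phi_s)\partial_s$ of ${\bf K}(s)$ kills all $\Phi_j$, so it preserves their ${\bf K}$-span. This span has finite codimension in ${\bf K}[s]$. Hence at any point it contains polynomials with all but finitely many orders of vanishing. Suppose that $\Phi_x/\Phi_s$ has a pole of order $e\ge1$ at some point $s_0$. Then ${\frak d}$ lowers every nonzero order at $s_0$ by exactly $e+1$. Starting from an order which is not divisible by $e+1$, we arrive at a polynomial with a pole, which is absurd. So $\Phi_x/\Phi_s$ is a polynomial in $s$. Its degree is negative, hence $\Phi_x=0$. It follows that the $\Phi_j$ do not depend on $x$ either.

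By (\ref{nf}) the polynomial $\Phi\ne s^a$ has no constant term and no term $s^{a-1}$. Therefore every root $s_b$ of $\Phi'$ has multiplicity less than $a-1$. Expanded in powers of $s-s_b$, the operator $\widetilde P$ is admissible for the exponent $\tilde\mu=\mu-\rho$. So the induction hypothesis applies to it at each $s_b$.

Put $\tilde\delta=\min(2\tilde\mu,\,{\rm ord}_z\widetilde P_x)\ge1$, and let $\Gamma_1(x,s)$ be the coefficient of $z^{\tilde\delta}$ in $\widetilde P_x$. Its degree in $s$ is at most $a-2$, so $\Gamma_1/\Phi'$ is the sum of its principal parts. If $\tilde\delta<2\tilde\mu$, these parts vanish and $\Gamma_1=0$, contrary to the choice of $\tilde\delta$. Thus $\tilde\delta=2\tilde\mu$ and
$$
\Gamma_1=\Phi'(s)\sum_b\frac{v_b'(x)}{s-s_b}=av'(x)s^{a-2}+\ldots,\qquad v=\sum_bv_b\in{\cal K}.
$$
Now $\partial_xc_i=z^{(a-i)\rho}\partial_x\tilde c_i$ is divisible by $\hbar^2z^{(a-2-i)\rho}$, and $\partial_xc_{a-2}\equiv a\hbar^2v'$ modulo $z\hbar^2$. This is (\ref{goal}), and the theorem is proved.

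\section*{3. Decomposition into plane waves.}

The next result holds for any supercomplete ring, whether or not it contains a Schr\"odinger operator. We write $\partial_\nu=(\nu,\nabla_k)$.

{\bf Theorem 3.1.} {\it After conjugation of a supercomplete ring $R$ by a nowhere vanishing function, the terms $Q_1$ of its elements do not depend on $x$. There are finitely many non-proportional irreducible homogeneous polynomials $h_j$, vectors $\nu_j$ with $\partial_{\nu_j}h_j\ne0$, and nonconstant $v_j\in{\cal K}$ with the following property. For every $Q\in R$ the polynomial $\partial_{\nu_j}q$ is divisible by $h_j$, and
\begin{equation}\label{q2}
Q_2(x,k)-\sum_jv_j((\nu_j,x))\,\frac{\partial_{\nu_j}h_j\;\partial_{\nu_j}q}{h_j}
\end{equation}
does not depend on $x$. If $R$ contains a Schr\"odinger operator, no conjugation is needed.}

{\bf Proof.} Let $\delta=1$ or $2$. For $\delta=2$ assume that all $Q_1$ are already independent of $x$. Then $\nabla_xQ_\delta$ depends only on $q$, and the map $q\mapsto\nabla_xQ_\delta$ satisfies the Leibniz rule. This derivation of $S$ extends to $\C(k)$, so
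\begin{equation}\label{H}
\nabla_xQ_\delta=H(x,k)\,\nabla_kq .
\end{equation}
The entries of the matrix $H$ lie in the algebraic tensor product ${\cal O}(\Omega)\otimes\C(k)$ and are homogeneous of degree $1-\delta$ in $k$. The leading term of the equation $[Q,Q']=0$ is $(\nabla_kq,H\nabla_kq')=(\nabla_kq',H\nabla_kq)$. The vectors $\nabla_kq$ span $\C(k)^n$. Hence $H$ is symmetric, and by (\ref{H}) its columns are gradients in $x$. We shall determine its poles.

{\it Reduction to one dimension.} Let $Z=\{h=0\}$, where $h$ is irreducible and homogeneous. By (S1) there are homogeneous $q_2,\ldots,q_n\in S$ which are algebraically independent on $Z$. At a generic point $k^0\in Z$ the equations $q_i=q_i(k^0)$ define a smooth germ of a curve $C$ transversal to $Z$. Let $\nu$ be its tangent vector at $k^0$. Take any point $x^0\in\Omega$ and any vector $e$ with $(e,\nu)=1$. Use affine coordinates with origin $x^0$ and first basis vector $e$, so that $k_1=(e,k)$.

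Put $\xi=\eps\partial-k^0$, and consider the algebra $\C[[x,\xi,\eps]]$ with $[\xi_i,x_j]=\eps\delta_{ij}$. An operator $Q\in R$ of order $N$ gives its element
$$
\widehat Q=\eps^NQ=q(k^0+\xi)+\eps\,Q_1(x,k^0+\xi)+\ldots
$$
Let $Y_2,\ldots,Y_n$ be the elements obtained in this way from operators with highest symbols $q_i$, with the constants $q_i(k^0)$ subtracted. They commute, and modulo $\eps$ they form together with $\xi_1$ a system of formal coordinates. Hence every element of the algebra has a unique expansion $\sum_\beta f_\beta(x,\xi_1,\eps)Y^\beta$. The left ideal $I$ generated by the $Y_i$ is given by the condition $f_0=0$.

Let $\bar Q$ be the term $f_0$ in the expansion of $\widehat Q$. For $Q'\in R$ we have $I\widehat Q'\subset I$, so $\widehat Q\widehat Q'\equiv\bar Q\bar Q'$ modulo $I$. Thus the elements $\bar Q$ commute. The variables $x_2,\ldots,x_n$ enter them as parameters, and we set these variables equal to zero. We obtain commuting elements of ${\cal W}$ with $p=\xi_1$, $z=\eps$ and $\mu=1$. The reduction of $\bar Q$ modulo $\eps$ is $F(\xi_1)=q|_C$. By (\ref{cond}) all $\varkappa h^j$ lie in $S$, so $\bar Q$ is admissible for $q=\varkappa h$.

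Modulo $\eps^\delta$ the elements $\widehat Q$ and $Y_i$ do not depend on $x$, and hence neither do the $f_\beta$. Let $a_i(\xi_1)$ be the coefficient of $Y_i$ in $\widehat Q$ modulo $\eps$. On $C$ we have
$$
\nabla_kq=F'e+\sum_ia_i\nabla_kq_i .
$$
Let $\Gamma$ be the coefficient of $\eps^\delta$ in $\partial_{x_1}\bar Q$. Differentiate the expansion of $\widehat Q$ in $x_1$, take the coefficient of $\eps^\delta$ and restrict it to $C$. By (\ref{H}) the result is
$$
(e,H\nabla_kq)=\Gamma+\sum_ia_i\,(e,H\nabla_kq_i).
$$
Therefore $\Gamma/F'=(e,He)|_C$. Theorem 2.1 now shows that the function $(e,H(x^0+te,k)e)$ of $k\in C$ has no pole at $k^0$ if $\delta=1$. If $\delta=2$, its principal part is
\begin{equation}\label{pp}
v'(t)/(e,k-k^0),\qquad v\in{\cal K}.
\end{equation}
Since $x^0$ and $e$ can vary, $H$ has a pole of order at most $\delta-1$ along $Z$.

{\it The case $\delta=1$.} The matrix $H$ has degree zero and no poles, so it depends only on $x$. It is the Hessian of a function $\varphi$, and the operators $e^{\varphi}Qe^{-\varphi}$ have $Q_1$ independent of $x$. If $L\in R$, then (\ref{H}) gives $Hk=0$, so $H=0$.

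{\it The case $\delta=2$.} Suppose that $H$ has a pole along $Z$. The vectors $H\nabla_kq_i$ are polynomial in $k$, so the symmetric matrix $(hH)(x,k^0)$ kills all $\nabla_kq_i(k^0)$. Thus it equals $w(x)\,\nu\otimes\nu$. Its columns are gradients, so $w$ depends only on $(\nu,x)$. Using (\ref{pp}) at the centre of $\Omega$, we get
\begin{equation}\label{res}
(hH)(x,k^0)=\partial_\nu h(k^0)\;v'_{k^0}((\nu,x))\;\nu\otimes\nu,\qquad v_{k^0}\in{\cal K}.
\end{equation}

As $k^0$ varies, the functions (\ref{res}) stay in a finite-dimensional space. For generic $k^0$ they are nonzero, hence not polynomial by Lemma 1.3. Nonpolynomial functions of pairwise non-proportional linear forms are linearly independent, because a product of directional derivatives kills all of them but one. So the direction of $\nu$, which is a rational function of $k^0\in Z$, takes finitely many values. Hence it is constant, and we fix $\nu$.

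Now $v'_{k^0}$ is a linear combination of fixed meromorphic functions with coefficients rational in $k^0$. For each $t_0$ its Laurent coefficient at $(t-t_0)^{-3}$ is twice the order of the zero of the corresponding $\tau$. Being an integer, it does not depend on $k^0$. By Lemma 1.3 neither does $v'_{k^0}$.

Let $h_j=0$ be all the polar components of $H$. The matrix
$$
H-\sum_jv_j'((\nu_j,x))\,\frac{\partial_{\nu_j}h_j}{h_j}\;\nu_j\otimes\nu_j
$$
has degree $-1$ and no poles, so it vanishes. This gives (\ref{q2}). We have $\partial_{\nu_j}h_j\ne0$ by transversality, and $h_j$ divides $\partial_{\nu_j}q$ because $H\nabla_kq$ is polynomial. The theorem is proved.

\medskip
{\bf Corollary 3.2.} {\it An algebraically integrable potential has the form (\ref{waves}), where ${\cal A}$ is a finite set of noncollinear unit vectors and $u_\alpha=-2v_\alpha$ with nonconstant $v_\alpha\in{\cal K}$. For every $q\in S$ and $\alpha\in{\cal A}$ we have $\partial_\alpha q=0$ on the hyperplane $(\alpha,k)=0$.}

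{\bf Proof.} Take $Q=L$, so that $q=-k^2$ and $Q_2=u$. Then $h_j$ divides $(\nu_j,k)$, and we may take $h_j=(\nu_j,k)$. Hence $(\nu_j,\nu_j)=\partial_{\nu_j}h_j\ne0$. It remains to rescale $\nu_j$ and $v_j$.

\section*{4. Monodromy.}

We now know that $u$ is meromorphic in $\C^n$. Let $\widetilde U$ be the universal covering of the complement of its poles. By Lemma 1.2 the ring $R$ extends to $\widetilde U$, but its coefficients could be multivalued in $\C^n$. For this reason we work with a convergent BA function.

{\bf Lemma 4.1.} {\it Let $\varkappa(k)\ne0$. For small $\eps\ne0$ there is a holomorphic solution on $\widetilde U$ of an equation $L\psi=E(\eps)\psi$ of the form
$$
\psi=e^{(k,x)/\eps}a(x,\eps).
$$
Here $\eps^2E$ is holomorphic at $\eps=0$ with the value $-k^2$, the function $a$ is holomorphic near $\widetilde U\times\{0\}$, and $a(x,0)$ is the exponential of a linear function.}

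{\bf Proof.} Let ${\cal O}={\cal O}(\widetilde U)$ and ${\cal D}={\cal O}[\partial]$. The commutative ring ${\cal R}={\cal O}\otimes R$ acts on ${\cal D}$ by $(f\otimes Q)\cdot B=fBQ$. The highest symbols show that ${\cal R}\cdot1$ is a free submodule. They also show that ${\cal D}$ is generated by $e_1(\partial)=1,\ldots,e_l(\partial)$, where the $e_i$ are homogeneous generators of $\C[k]$ over $S$.

Take $K\in R$ with highest symbol $\varkappa$. By (\ref{cond}),
$$
K\cdot e_i\equiv\sum_jb_{ij}\cdot e_j\pmod{{\cal R}\cdot1},\qquad {\rm ord}\,b_{ij}<\deg\varkappa+\deg e_i-\deg e_j .
$$
Thus $A_0=\det(K\delta_{ij}-b_{ij})\in{\cal R}$ has highest symbol $\varkappa^l$ and kills ${\cal D}/{\cal R}\cdot1$. In particular, $A_0\cdot\partial_i=A_i\cdot1$, where $A_i\in{\cal R}$ has highest symbol $\varkappa^lk_i$.

Let $\lambda:R\to\C$ be a character for which the function $\lambda(A_0)\in{\cal O}$ is not identically zero. After inverting this function, the ${\cal D}$-module ${\cal D}\otimes_R\C_\lambda$ becomes free of rank one over the functions, with $\partial_i$ multiplying the generator by $\chi_i=\lambda(A_i)/\lambda(A_0)$. So the form $\sum\chi_idx_i$ is closed, and $\psi=\exp\int\sum\chi_idx_i$ satisfies $Q\psi=\lambda(Q)\psi$ for all $Q\in R$. The functions $e_i(\partial)\psi$ satisfy a linear first order system with coefficients in ${\cal O}$. Hence $\psi$ extends to all of $\widetilde U$.

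Let $R_N$ be the space of operators of order at most $N$ in $R$. The algebra $\sum_N\eps^NR_N$ is finitely generated and flat over $\C[\eps]$, and its fibre at $\eps=0$ is $S$. This fibre is smooth at the image of $k$, since $S[\varkappa^{-1}]=\C[k][\varkappa^{-1}]$. So there is a local holomorphic section through this point. It gives characters $\lambda_\eps$ such that $\eps^N\lambda_\eps(Q)$ is holomorphic at $\eps=0$ with the value $q(k)$.

For these characters $\eps\chi$ is holomorphic near $\widetilde U\times\{0\}$, and $\chi=k/\eps+\chi^0(x)+\ldots$. The subleading term of $Q\psi=\lambda_\eps(Q)\psi$ shows that $(\nabla_kq,\chi^0)+Q_1$ does not depend on $x$. The same holds for $Q_1$, and the vectors $\nabla_kq(k)$ span $\C^n$. So $\chi^0$ is constant. Normalising $a$ to be $1$ at a base point, we obtain the lemma.

\medskip
{\bf Theorem 4.2.} {\it An algebraically integrable Schr\"odinger operator has trivial local monodromy around every polar hyperplane.}

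For eigenfunctions with a finite expansion in $k$ this is \cite[Theorem 2.2]{CFV}; see also \cite{CEO,Ch2}. The last part of the following proof is the sign argument of \cite{DG,CFV}.

{\bf Proof.} We work in a small polydisc around a generic point of the hyperplane $x_1=0$. By Corollary 3.2 and Lemma 1.3, the potential has an expansion (\ref{laur}) in which $m>0$ and $m(m+1)/2$ is an integer. So $m$ is either an integer or irrational. Take $\psi$ from Lemma 4.1 with $k_1\ne0$.

The equation $x_1^2(L-E)\psi=0$ is Fuchsian, with exponents $-m$ and $m+1$. By \cite{Ma}, all its holomorphic solutions on the universal covering of the complement of $x_1=0$ in the polydisc are given by the method of Frobenius. This means that near the hyperplane
\begin{equation}\label{frob}
\psi=x_1^{-m}f+x_1^{m+1}g\quad(2m\notin{\bf Z}),\qquad
\psi=x_1^{-m}f+x_1^{m+1}g\log x_1\quad(m\in{\bf Z}),
\end{equation}
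with holomorphic $f$ and $g$. Let $M$ denote the continuation around $x_1=0$. In the first case $(M-e^{2\pi im})(M-e^{-2\pi im})a=0$. This fails at $\eps=0$, since $a(x,0)$ is single-valued and nonzero. So $m$ is an integer.

We need the following observation. Let $e^{(k,x)/\eps}b(x,\eps)$ be a solution, where $b$ is holomorphic in the polydisc for small $|\eps|$, including $\eps=0$, and vanishes on $x_1=0$. Then $b=0$. Indeed, the first nonzero coefficient $b_j$ of its expansion in $\eps$ would satisfy $(k,\nabla_x)b_j={\rm const}\cdot b_j$ and vanish on a hyperplane transversal to $k$.

By (\ref{frob}), for each $\eps\ne0$ the function $(M-1)a$ is holomorphic in the polydisc and vanishes on $x_1=0$. By Cauchy's formula in $x_1$ it is also holomorphic at $\eps=0$. Hence it is zero. Thus
$$
\psi=\sum_{s\ge0}\psi_s(x',\eps)\,x_1^{s-m},
$$
and $x_1^ma$ is holomorphic in $(x,\eps)$, again by Cauchy's formula. The equation becomes
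\begin{equation}\label{rec}
s(2m+1-s)\psi_s=(\Delta'+E)\psi_{s-2}-\sum_{i\ge0}c_i\psi_{s-2-i},
\end{equation}
where $\Delta'$ is the Laplacian in $x'$. If $\psi_0=0$, then $\psi_s=0$ for $s\le2m$, and the observation gives $a=0$. So $\psi_0\ne0$.

To the leading order in $\eps$, the operator $\Delta'+E$ acts as multiplication by $\sigma=-k_1^2/\eps^2$. By induction, $\psi_{2j}\sim A_j\sigma^j\psi_0$ with constants $A_j>0$ for $0\le j\le m$. Suppose that the least odd index $r$ with $c_r\ne0$ satisfies $r\le2m-1$. Then $\psi_s=0$ for odd $s\le r$. For $s=r+2+2j\le2m+1$, the leading part of the right-hand side of (\ref{rec}) comes from $\sigma\psi_{r+2j}-c_r\psi_{2j}$. By induction it equals $-B_j\sigma^jc_r\psi_0$ with $B_j>0$. For $s=2m+1$ the left-hand side vanishes, and this contradiction proves the theorem.

\section*{5. Interaction of plane waves and the Weierstrass function.}

By Lemma 1.3 we can write $u_\alpha=f_\alpha\circ\iota_\alpha$ with a rational function $f_\alpha$ on a group $G_\alpha$. Let $G\subset\prod_\alpha G_\alpha$ be the Zariski closure of the image of the homomorphism $\iota(x)=\big(\iota_\alpha((\alpha,x))\big)_\alpha$, and let $\pi_\alpha:G\to G_\alpha$ be the projections. Every point $g=(g_\alpha)\in G$ defines a meromorphic potential
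$$
u^g(x)=u_0+\sum_\alpha u_\alpha^g((\alpha,x)),\qquad u^g_\alpha(t)=f_\alpha(g_\alpha+\iota_\alpha(t)).
$$

{\bf Lemma 5.1.} {\it For every $g\in G$ the operator $-\Delta+u^g$ is algebraically integrable in some ball. In particular, it has trivial local monodromy around all its polar hyperplanes.}

{\bf Proof.} Let $G^\circ\subset G$ be an affine open set on which all $f_\alpha\circ\pi_\alpha$ are regular. Pass to a smaller ball $\Omega'\subset\Omega$ with $\iota(\Omega')\subset G^\circ$. Then $\C[G^\circ]$ embeds in ${\cal O}(\Omega')$. Let ${\cal B}$ be the algebra generated by it and by all derivatives of the coefficients of the operators from $R$. It is a countably generated domain, closed under differentiation.

Apply Chevalley's theorem to an increasing sequence of finitely generated subalgebras exhausting ${\cal B}$. We find that for $g'$ outside a countable union of proper subvarieties, the maximal ideal of $g'$ generates a proper ideal of ${\cal B}$. All residue fields at maximal ideals of ${\cal B}$ have countable dimension, so they equal $\C$. Hence evaluation at $g'$ extends to a homomorphism $\varphi:{\cal B}\to\C$.

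The map $b\mapsto\sum_\beta\varphi(\partial^\beta b)x^\beta/\beta!$ is a homomorphism of differential algebras from ${\cal B}$ to $\C[[x]]$. It sends $u$ to $u^{g'}$, and $R$ to a commutative ring with the same highest symbols. By Lemma 1.2 the coefficients converge in a common ball. So $u^{g'}$ is algebraically integrable.

The coset $g+\iota(\C^n)$ is Zariski dense, so by Baire's theorem it contains such a point $g'$. The potential $u^g$ is then a translate of $u^{g'}$, and the lemma follows.

\medskip
Since $f_\alpha$ is nonconstant and has no poles along the boundary, it has a pole in $G_\alpha$. Let $\Theta\subset G_\alpha$ be an irreducible polar divisor. It is not invariant under the dense subgroup $\iota_\alpha(\C)$, so the flow is transversal to $\Theta$ at a generic point $g_\alpha$. Lemma 5.1 gives
\begin{equation}\label{gen}
u_\alpha^g(t)=m_\Theta(m_\Theta+1)t^{-2}+\sum_{s\ge0}d_st^s ,
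\end{equation}
where the positive integer $m_\Theta$ does not depend on the generic point. For every $g\in G$ over such a point, and odd $s<2m_\Theta$, it also gives
\begin{equation}\label{gloc}
s!\,d_s+\sum_{\beta\ne\alpha}(\alpha,\beta)^s\,(u_\beta^g)^{(s)}((\beta,x))=0\qquad\mbox{for }(\alpha,x)=0 .
\end{equation}

{\bf Theorem 5.2.} {\it Let $\alpha\ne\beta$ and $(\alpha,\beta)\ne0$. Let $\Theta$ and $\Theta'$ be irreducible polar divisors of $f_\alpha$ and $f_\beta$. Then $\Theta$ and $\Theta'$ are cosets of connected algebraic subgroups of codimension one, and the quotient groups $E_\Theta$ and $E_{\Theta'}$ are isogenous.}

{\bf Proof.} The vectors $\alpha$ and $\beta$ are independent, so the homomorphism $G\to G_\alpha\times G_\beta$ is surjective. Let $N$ be its kernel. Let $Y$ be a component of the preimage of $\Theta\times\Theta'$ which dominates this product.

Take a generic $g\in Y$, and consider (\ref{gloc}) with $s=1$. The term with the index $\beta$ is singular at $x=0$, so another term must be singular there too. Since $Y$ is irreducible, there is a vector $\gamma\in{\cal A}$, different from $\alpha$ and $\beta$, such that $\pi_\gamma(Y)$ lies in the polar divisor of $f_\gamma$.

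Put $A=G_\gamma/\pi_\gamma(N)$. The identity component of $N$ preserves $Y$. Therefore $\pi_\gamma(Y)+\pi_\gamma(N)$ lies in finitely many translates of a divisor, and the image of $Y$ in $A$ is not dense. The homomorphism $G\to A$ has the form $\phi\circ\pi_\alpha+\phi'\circ\pi_\beta$ with homomorphisms $\phi:G_\alpha\to A$ and $\phi':G_\beta\to A$. The points $\iota(x)$ with $(\beta,x)=0$ have trivial image in $G_\beta$ and dense image in $G_\gamma$. So $\phi$ is surjective, and in the same way so is $\phi'$.

Let $X$ and $X'$ be the closures of $\phi(\Theta)$ and $\phi'(\Theta')$. They are irreducible of codimension at most one in $A$, and $X+X'$ is not dense. Hence both are divisors, and the closure of $X+X'$ equals $X+y$ for every $y\in X'$. So the stabiliser of $X$ contains a translate of $X'$. Its identity component $A^0$ therefore has codimension one, and both $X$ and $X'$ are cosets of $A^0$.

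Thus $\Theta$ and $\Theta'$ are components of fibres of surjective homomorphisms onto the same one-dimensional group $A/A^0$. This proves the theorem.

\medskip
Join two vectors of ${\cal A}$ by an edge if they are not orthogonal. Suppose that $\alpha$ is not an isolated vertex of this graph. For each polar divisor $\Theta$ of $f_\alpha$, the map $\iota_\alpha$ identifies $E_\Theta$ with $\C/\Lambda_\Theta$, where $\Lambda_\Theta$ is discrete. Let $a_\Theta$ be the image of $\Theta$.

The function $\wp_{\Lambda_\Theta}(t-a_\Theta)$ is rational on $E_\Theta$ and finite at its points at infinity. A boundary divisor of $\bar G_\alpha$ is invariant under $G_\alpha$, so it either dominates $\bar E_\Theta$ or goes to a point at infinity. Hence the pull-back of this function to $\bar G_\alpha$ has a pole only along $\Theta$. By (\ref{gen}), subtracting these pull-backs with the coefficients $m_\Theta(m_\Theta+1)$ removes all poles of $f_\alpha$ on $\bar G_\alpha$. We conclude that
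\begin{equation}\label{wp}
u_\alpha(t)={\rm const}+\sum_\Theta m_\Theta(m_\Theta+1)\,\wp_{\Lambda_\Theta}(t-a_\Theta).
\end{equation}
The same formula, with other constants $a_\Theta$, holds for all $u^g_\alpha$.

{\bf Lemma 5.3.} {\it Every $u_\alpha$ is a finite-gap potential.}

{\bf Proof.} We first show that $d_s=0$ in (\ref{gen}) for odd $s<2m_\Theta$. If $\alpha$ is isolated, this is (\ref{gloc}). Otherwise restrict (\ref{gloc}) to a generic line $x=te$ in the hyperplane and integrate. By (\ref{wp}), the function $d_st$ is, up to a constant, a finite linear combination of shifted and rescaled functions $\wp_\Lambda^{(s-1)}$. Such a combination is bounded outside the discs of a fixed small radius around the poles of its terms. The complement of these discs is unbounded, so $d_s=0$.

Now consider the differential polynomials $F_j$ of the KdV hierarchy in a function $y$, defined by $F_0=1$ and
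$$
F_{j+1}'=F_j'''-4yF_j'-2y'F_j .
$$
Let $y$ be the series (\ref{gen}), and put $m=m_\Theta$. The operator on the right sends $t^s$ to
$$
(s-1)(s+2m)(s-2m-2)\,t^{s-3}+O(t^{s-1}),
$$
and the odd part of $y$ is $O(t^{2m+1})$. By induction, all $F_j$ lie in $t^{-2m}\C[[t^2]]+\C[[t]]$.

So the rational functions $F_j[f_\alpha]$ on $\bar G_\alpha$, with derivatives taken along the flow, have poles of order at most $2m_\Theta$ along each $\Theta$ and no other poles. They are therefore linearly dependent. This is a stationary KdV equation for $u_\alpha$, which means that $-\partial^2+u_\alpha$ commutes with an operator of odd order.

\medskip
{\bf Proof of Theorem 1.1.} Part 1 follows from Corollary 3.2 and Lemma 5.3, and part 2 is Theorem 4.2.

For part 3, let $V_1,\ldots,V_r$ be the spans of the connected components of the graph on ${\cal A}$. They are mutually orthogonal. Let $k\in V_i\cap V_i^\perp$. By Corollary 3.2, every $q\in S$ has zero derivative at $k$ in all directions from $V_i$, and in particular in the direction of $k$. By Euler's formula, $q(k)=0$ for all homogeneous $q\in S$ of positive degree. So $k=0$ by (S1).

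Thus $\C^n$ is the orthogonal direct sum of the $V_i$ and of some lines along which $u$ is constant, and $L$ splits accordingly. A component with one vertex gives a one-dimensional finite-gap operator. In any other component all groups $E_\Theta$ are isogenous by Theorem 5.2. So there is one discrete subgroup $\Lambda$ such that each $\Lambda_\Theta$ contains $\lambda^{-1}\Lambda$ with finite index, for some $\lambda=\lambda_\Theta\ne0$. Then
$$
\wp_{\Lambda_\Theta}(t)={\rm const}+\sum_{\omega\in\Lambda_\Theta/\lambda^{-1}\Lambda}\lambda^2\wp_\Lambda(\lambda(t-\omega)).
$$
Substituting this into (\ref{wp}), we obtain (\ref{cm}) with the vectors $\alpha_j=\lambda_\Theta\alpha$. The theorem is proved.

\section*{6. Rational potentials and equipped configurations.}

Let an algebraically integrable potential be rational. Then each $u_\alpha$ has finitely many poles. By Lemma 1.3 and Theorem 4.2 the potential is, up to a constant, that of an affine locus configuration:
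\begin{equation}\label{rat}
u=\sum_j\frac{m_j(m_j+1)(\alpha_j,\alpha_j)}{((\alpha_j,x)+c_j)^2}.
\end{equation}

We recall the following facts about an arbitrary affine locus configuration from \cite[Sections 3 and 5]{CFV} and \cite{Ch1}. The hyperplanes with a given unit normal $\alpha$ form a one-dimensional locus configuration. Its potential $u_\alpha$ corresponds to a space $W^{(\alpha)}$ of Laurent series in $\lambda$, with
$$
\lambda^{m_\alpha}\C[[\lambda]]\subset W^{(\alpha)}\subset\lambda^{-m_\alpha}\C[[\lambda]] .
$$
For each $t$ the one-dimensional BA function $r_\alpha(\lambda,t)e^{\lambda t}$ lies in $W^{(\alpha)}$. The factor $r_\alpha$ is rational and tends to $1$ as $t\to\infty$.

The vectors $\alpha$ with the spaces $W^{(\alpha)}$ form the {\it equipped configuration} to which (\ref{rat}) is dual. A BA function of it is a function $P(k,x)e^{(k,x)}/A(k)$, where $A=\prod_\alpha(\alpha,k)^{m_\alpha}$ and $P$ is a polynomial in $k$ with highest term $A$. Its Laurent expansion in the direction $\alpha$, at any point of the hyperplane $(\alpha,k)=0$ off the other such hyperplanes, is required to lie in $W^{(\alpha)}$. The existence of this function was conjectured in \cite[Section 5.2]{CFV}.

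{\bf Theorem 6.1.} {\it For every affine locus configuration the corresponding equipped configuration has a BA function.}

{\bf Proof.} Put $B=\prod_j((\alpha_j,x)+c_j)^{m_j}$ and $M=\deg B$. Let $V$ be the space of functions $\phi$ such that $B\phi$ is entire and the normal Laurent expansion of $\phi$ at the $j$-th hyperplane has no terms of orders $-m_j+1,-m_j+3,\ldots,m_j-1$. It is preserved by $L$. Berest's formula
$$
\psi=\Big[(-2)^MM!\prod_j(\alpha_j,k)^{m_j}\Big]^{-1}(L+k^2)^M\big[Be^{(k,x)}\big]=\frac{N(k,x)}{B(x)}\,e^{(k,x)}
$$
gives an element of $V$ with $L\psi=-k^2\psi$ and $\psi=(1+o(1))e^{(k,x)}$ as $k\to\infty$ \cite[Theorem 5.1]{CFV}. The formula also shows that $N$ is a polynomial in $x$ with the same highest homogeneous part as $B$. It suffices to check the conditions $W^{(\alpha)}$, because they include the bounds on the poles in $k$.

Choose orthonormal coordinates with $(\alpha,x)=x_1$. Write $B=B_1(x_1)B_2(x)$, where $B_1$ collects the hyperplanes with normal $\alpha$, and put $M_i=\deg B_i$. The highest part of $N/B$ with respect to $x'$ is killed by $-\partial_1^2-2k_1\partial_1+u_\alpha(x_1)$. It is rational in $x_1$, so it equals $r_\alpha(k_1,x_1)$ times a function of $x'$. Hence the highest part of $N$ with respect to $x'$ is $b(x')B_1r_\alpha$, where $b$ is a homogeneous polynomial and $B_1r_\alpha$ is monic of degree $M_1$ in $x_1$.

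Since $N$ and $B$ have the same highest homogeneous part, we get $\deg b=M_2$, and $b$ is the highest part of $B_2$ with respect to $x'$. Thus
\begin{equation}\label{neg}
\deg_{x'}\big(N/B-r_\alpha(k_1,x_1)\big)<0 .
\end{equation}

Fix $k^0=(0,k')$ with $(\beta,k^0)\ne0$ for all other normals $\beta$. Let $\ell$ be a finite linear combination of Laurent coefficients in $k_1$ which vanishes on $W^{(\alpha)}$. We must show that $\ell(\psi)=0$. This function lies in $V$, and by (\ref{neg}) it has the form
\begin{equation}\label{form}
e^{(k^0,x)}N_*(x)/B(x),\qquad N_*\in\C[x],\quad\deg_{x'}N_*<M_2 .
\end{equation}
The operator $L+(k^0,k^0)$ preserves the set of functions (\ref{form}) in $V$ and lowers the total degree of $N_*$. So if $\ell(\psi)\ne0$, this operator kills some nonzero function (\ref{form}).

For that function the highest homogeneous part of $N_*/B$ is invariant under translations along $k^0$. It therefore has no poles on the hyperplanes $(\beta,x)=0$ with $\beta\ne\alpha$. Hence the highest homogeneous part of $N_*$ is divisible by that of $B_2$, and $\deg_{x'}N_*\ge M_2$. This contradiction proves the theorem.

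\medskip
{\bf Corollary 6.2.} {\it Up to an additive constant, every algebraically integrable Schr\"odinger operator with a rational potential comes from the BA function of an equipped configuration.}

\section*{7. Concluding remarks.}

{\bf 7.1.} Theorem 1.1 reduces the search for algebraically integrable Schr\"odinger operators to the locus conditions for the potentials (\ref{cm}). We have not solved these conditions, and we do not claim that a trigonometric or elliptic summand is periodic. For the known solutions, and for the passage from the locus conditions back to integrability, see \cite{Ch1,CFV,CEO}.

\noindent {\bf 7.2.} Condition (S1) excludes the locus configurations whose normals span a degenerate subspace, as the proof of Theorem 1.1 shows. Theorem 6.1 does not use this condition and applies to them as well. The Remark in Section 1 shows that a classification without (S1) would have to allow arbitrary functions of isotropic coordinates.

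\begin{thebibliography}{99}

\bibitem{BL} Yu.Yu. Berest, I.M. Lutsenko, Huygens' principle in Minkowski spaces and soliton solutions of the Korteweg--de Vries equation. Commun. Math. Phys. {\bf 190} (1997), 113--132.

\bibitem{BV1} Yu.Yu. Berest, A.P. Veselov, On the singularities of potentials of exactly soluble Schr\"odinger equations and on Hadamard's problem. Russian Math. Surveys {\bf 53}:1 (1998), 208--209.

\bibitem{BV2} Yu.Yu. Berest, A.P. Veselov, On the structure of singularities of integrable Schr\"odinger operators. Lett. Math. Phys. {\bf 52} (2000), 103--111.

\bibitem{BEG} A. Braverman, P. Etingof, D. Gaitsgory, Quantum integrable systems and differential Galois theory. Transform. Groups {\bf 2} (1997), 31--56.

\bibitem{Ch1} O.A. Chalykh, Darboux transformations for multidimensional Schr\"odinger operators. Russian Math. Surveys {\bf 53}:2 (1998), 377--379.

\bibitem{Ch2} O. Chalykh, Algebro-geometric Schr\"odinger operators in many dimensions. Phil. Trans. R. Soc. A {\bf 366} (2008), 947--971.

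\bibitem{CEO} O. Chalykh, P. Etingof, A. Oblomkov, Generalized Lam\'e operators. Commun. Math. Phys. {\bf 239} (2003), 115--153.

\bibitem{CFV} O.A. Chalykh, M.V. Feigin, A.P. Veselov, Multidimensional Baker--Akhiezer functions and Huygens' Principle. Commun. Math. Phys. {\bf 206} (1999), 533--566.

\bibitem{ChV} O.A. Chalykh, A.P. Veselov, Commutative rings of partial differential operators and Lie algebras. Commun. Math. Phys. {\bf 126} (1990), 597--611.

\bibitem{DMN} B.A. Dubrovin, V.B. Matveev, S.P. Novikov, Non-linear equations of Korteweg--de Vries type, finite-zone linear operators, and Abelian varieties. Russian Math. Surveys {\bf 31}:1 (1976), 59--146.

\bibitem{DG} J.J. Duistermaat, F.A. Gr\"unbaum, Differential equations in the spectral parameter. Commun. Math. Phys. {\bf 103} (1986), 177--240.

\bibitem{GD} I.M. Gelfand, L.A. Dickey, Fractional powers of operators and Hamiltonian systems. Funct. Anal. Appl. {\bf 10} (1976), 259--273.

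\bibitem{K} I.M. Krichever, Methods of algebraic geometry in the theory of non-linear equations. Russian Math. Surveys {\bf 32}:6 (1977), 185--213.

\bibitem{KOZ} H. Kurke, D. Osipov, A. Zheglov, Commuting differential operators and higher-dimensional algebraic varieties. Selecta Math. {\bf 20} (2014), 1159--1195.

\bibitem{Ma} T. Mandai, The method of Frobenius to Fuchsian partial differential equations. J. Math. Soc. Japan {\bf 52} (2000), 645--672.

\bibitem{Mu} D. Mumford, An algebro-geometric construction of commuting operators and of solutions to the Toda lattice equation, Korteweg--de Vries equation and related non-linear equations. Proc. Int. Symp. on Algebraic Geometry (Kyoto, 1977), 115--153.

\bibitem{OOS} H. Ochiai, T. Oshima, H. Sekiguchi, Commuting families of symmetric differential operators. Proc. Japan Acad. Ser. A {\bf 70} (1994), 62--66.

\bibitem{SW} G. Segal, G. Wilson, Loop groups and equations of KdV type. Publ. Math. IHES {\bf 61} (1985), 5--65.

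\bibitem{Sei} A. Seidenberg, Derivations and integral closure. Pacific J. Math. {\bf 16} (1966), 167--173.

\bibitem{Se} J.-P. Serre, Quelques propri\'et\'es des groupes alg\'ebriques commutatifs. Ast\'erisque {\bf 69--70} (1979), 191--202.

\bibitem{VSCh} A.P. Veselov, K.L. Styrkas, O.A. Chalykh, Algebraic integrability for the Schr\"odinger equation and finite reflection groups. Theor. Math. Phys. {\bf 94} (1993), 182--197.

\end{thebibliography}

\end{document}
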